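\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\clC}{\mathcal{C}}
\newcommand{\clO}{\mathcal{O}}
\newcommand{\frB}{\mathfrak{B}}
\newcommand{\frF}{\mathfrak{F}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\frY}{\mathfrak{Y}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}

\begin{document}

\title[Isotropy strata and genus one Gopakumar--Vafa invariants]{Isotropy strata and the integrality of genus one Gopakumar--Vafa invariants of Calabi--Yau 4-folds}
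\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Klemm and Pandharipande that the genus one Gopakumar--Vafa invariants of a projective Calabi--Yau 4-fold are integers. The proof attaches a correction term to every isotropy stratum of the moduli space of stable maps, shows that the corrections have a universal form, and controls them by three local models. The same method shows that $\exp(24F_1)$ has integer coefficients for every projective Calabi--Yau manifold of dimension at least three, where $F_1$ is the genus one Gromov--Witten potential.
\end{abstract}

\maketitle

\section{Introduction}

Gromov--Witten invariants are rational numbers, because stable maps have automorphisms. For Calabi--Yau 3-folds, Gopakumar and Vafa \cite{GV98} predicted that an explicit change of variables turns them into integers, and Ionel and Parker \cite{IP18} proved this. Klemm and Pandharipande \cite{KP08} found the corresponding change of variables for Calabi--Yau 4-folds, where only genus zero and genus one occur, and conjectured integrality in both cases. The genus zero conjecture was also proved in \cite{IP18}. The genus one conjecture has been tested in many examples, and it underlies the sheaf-theoretic conjectures of Cao, Maulik and Toda \cite{CMT22}. To our knowledge, it has not been proved in general.

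The difficulty in dimension four is that rational curves move in one-parameter families. These families contain reducible curves and meet one another. All multiple covers of all these configurations contribute to the genus one invariants, so many different automorphism groups must be treated at once.

Bai and Zhang \cite{BZ20} met a similar difficulty when constructing the $\mathrm{SU}(n)$ Casson invariants. They assign a correction term to every stabilizer type, and determine the corrections inductively from local models. They name integer-valued refinements of Gromov--Witten invariants as a problem where such correction terms are wanted. In this paper, we follow that suggestion and prove the genus one conjecture.

We recall the definitions from \cite{KP08}. A \emph{Calabi--Yau manifold} will be a smooth connected complex variety $X$ with $K_X\cong\clO_X$. Suppose $X$ is projective of dimension $D$, and let $\beta\in H_2(X;\bZ)$ be a non-zero effective class. The moduli space of stable maps $\Mb_{g,n}(X,\beta)$ has virtual dimension $(D-3)(1-g)+n$. Let
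\[
N_{1,\beta}:=\deg\,[\Mb_{1,0}(X,\beta)]^{\vir},\qquad F_1(q):=\sum_\beta N_{1,\beta}\,q^\beta .
\]
Now let $D=4$, write $c_2=c_2(X)$, and define $N_{0,\beta},\,n_{0,\beta}\in H_4(X;\bQ)$ by
\begin{equation}\label{eqn_genus_zero}
N_{0,\beta}:=\ev_*[\Mb_{0,1}(X,\beta)]^{\vir}=\sum_{d\gamma=\beta}\frac{1}{d^2}\,n_{0,\gamma}.
\end{equation}
The \emph{meeting numbers} $m_{\beta,\gamma}=m_{\gamma,\beta}$ are zero unless $\beta$ and $\gamma$ are both non-zero and effective. Otherwise they are given recursively by
\begin{align}
m_{\beta,\gamma}&=n_{0,\beta}\cdot n_{0,\gamma}+m_{\beta,\gamma-\beta}+m_{\beta-\gamma,\gamma}\qquad(\beta\neq\gamma),\label{eqn_meet_1}\\
m_{\beta,\beta}&=n_{0,\beta}\cdot n_{0,\beta}+c_2\cdot n_{0,\beta}-\sum_{\gamma+\gamma'=\beta}m_{\gamma,\gamma'}.\label{eqn_meet_2}
\end{align}
Sums over pairs are always over ordered pairs. Let $\sigma(d)$ be the sum of the positive divisors of $d$. The \emph{genus one Gopakumar--Vafa invariants} $n_{1,\beta}\in\bQ$ are defined by
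\begin{multline}\label{eqn_KP}
F_1=\sum_\beta n_{1,\beta}\sum_{d\ge1}\frac{\sigma(d)}{d}q^{d\beta}
+\frac1{24}\sum_\beta (c_2\cdot n_{0,\beta})\log(1-q^\beta)\\
-\frac1{24}\sum_{\gamma,\gamma'}m_{\gamma,\gamma'}\log(1-q^{\gamma+\gamma'}).
\end{multline}

\begin{Theorem}\label{thm_KP}
Suppose $X$ is a projective Calabi--Yau 4-fold. Then $n_{1,\beta}\in\bZ$ for every $\beta$. Moreover, $c_2\cdot n_{0,\beta}$ is even for every $\beta$, and $\exp(12F_1)$ has integer coefficients.
\end{Theorem}

The first assertion is the genus one conjecture of \cite{KP08}. A part of the argument works in every dimension and gives the following result.

\begin{Theorem}\label{thm_24}
Suppose $X$ is a projective Calabi--Yau manifold of dimension $D\ge3$. Then $\exp(24F_1)$ has integer coefficients.
\end{Theorem}

The proof of Theorem \ref{thm_KP} begins with the holomorphic Euler characteristic of the virtual structure sheaf of $\Mb_{g,0}(X,\beta)$, for $g=0,1$. This is an integer. By Kawasaki's formula, it is the sum of a main term and one correction for every isotropy stratum. We do not compute the corrections. We show instead that they are linear in the Gromov--Witten invariants of the quotient curves, with coefficients that do not depend on $X$. The integrality of these coefficients can then be read off from three examples, and the theorem follows by induction on the degree.

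The paper is organized as follows. Section \ref{sec_series} rewrites the definitions above in terms of generating series. Section \ref{sec_curves} studies the stack of nodal curves with an automorphism, and Section \ref{sec_universal} proves that the correction terms are universal. Section \ref{sec_models} computes the local models, and Section \ref{sec_proofs} proves the two theorems.

We close the introduction with some remarks on related work.

No theorem of \cite{BZ20} is used below; what we take from that paper is the strategy. Counts of curves with weights on multiple covers go back to Taubes \cite{Tau96}, and were developed for 3-folds by Bai and Swaminathan \cite{BS24}. Bai and Xu \cite{BX22} extract integers from isotropy strata in a different way. The reduction of a universal statement to local models is also the principle of \cite{IP18} and of Pardon \cite{Par23}.

The application of Kawasaki's formula to stable maps is due to Givental and Tonita \cite{GT14}, and to Givental \cite{Giv17} in higher genus. Following predictions of Jockers and Mayr \cite{JM19}, Chou and Lee \cite{CL23} and Chou \cite{Cho24} used it to derive genus zero integrality from quantum $K$-theory by explicit computation. The $A_1$ and $A_2$ models below rest on the work of Bryan, Katz and Leung \cite{BKL01} and Maulik \cite{Mau09}.

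Pandharipande and Zinger \cite{PZ10} made an analogue of the Klemm--Pandharipande conjecture for 5-folds. Theorem \ref{thm_24} does not settle it, since it leaves a factor of $24$. Non-projective symplectic manifolds are not treated here.

\section{Generating series}\label{sec_series}

\subsection{Targets}
Our local models are not compact, so we work in the following generality.

\begin{Definition}
A \emph{target} is a pair $(X,\Lambda)$, where $X$ is a quasi-projective Calabi--Yau manifold with a chosen trivialization of $K_X$, and $\Lambda\subset H_2(X;\bZ)$ is closed under addition, such that the following hold.
\begin{enumerate}
\item There is a homomorphism $\deg:H_2(X;\bZ)\to\bZ$ that is positive on $\Lambda$, and $\Lambda$ has finitely many elements of each degree.
\item For $\beta\in\Lambda$, the stacks $\Mb_{g,n}(X,\beta)$ are proper, and every irreducible curve in the image of a stable map of class $\beta$ has its class in $\Lambda$.
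\end{enumerate}
\end{Definition}

A projective Calabi--Yau manifold is a target, with $\Lambda$ the set of classes of non-zero effective curves. All sums over curve classes will run over $\Lambda$. The definitions in the introduction make sense for every target, since the intersection pairing on $H_4(X;\bQ)$ does not require a 4-fold $X$ to be compact.

\subsection{Universal series}
In this subsection all targets have dimension four. Define
\[
s_\beta:=\frac12\Big(c_2\cdot n_{0,\beta}-\sum_{\gamma+\gamma'=\beta}m_{\gamma,\gamma'}\Big),
\]
and let
\[
G(q):=\sum n_{1,\beta}\,q^\beta,\qquad S(q):=\sum s_\beta\, q^\beta,\qquad M(q,p):=\sum m_{\beta,\gamma}\,q^\beta p^\gamma .
\]
We write $G(q^a)=\sum n_{1,\beta}q^{a\beta}$, $M(q^a,q^b)=\sum m_{\beta,\gamma}q^{a\beta+b\gamma}$, and so on. By comparing coefficients, the definition of $s_\beta$ and Equations \eqref{eqn_meet_1}--\eqref{eqn_KP} are equivalent to
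\begin{align}
\sum (c_2\cdot n_{0,\beta})\,q^\beta&=2S(q)+M(q,q),\label{eqn_c2}\\
\sum (n_{0,\beta}\cdot n_{0,\gamma})\,q^\beta p^\gamma&=M(q,p)-M(qp,p)-M(q,qp)-2S(qp),\label{eqn_pairing}\\
F_1(q)&=\sum_{d\ge1}\frac{\sigma(d)}{d}\,G(q^d)-\frac1{12}\sum_{d\ge1}\frac1d\,S(q^d).\label{eqn_F1}
\end{align}
In particular, these three equations determine $G$, $S$ and $M$.

\begin{Definition}\label{def_universal}
A rule that assigns a series $U(q)$ to every 4-dimensional target is called \emph{universal}, if there are complex numbers $A_a$, $B_a$ and $C_{a,b}=C_{b,a}$, independent of the target, such that
\[
U(q)=\sum_{a\ge1}A_a\,G(q^a)+\sum_{a\ge1}B_a\,S(q^a)+\sum_{a,b\ge1}C_{a,b}\,M(q^a,q^b).
\]
\end{Definition}

The genus zero invariants will enter through the two series
\[
P(q):=\sum (c_2\cdot N_{0,\beta})\,q^\beta,\qquad R(q,p):=\sum (N_{0,\beta}\cdot N_{0,\gamma})\,q^\beta p^\gamma .
\]

\begin{Lemma}\label{lem_universal}
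Every linear combination, finite or infinite, of the series $F_1(q^a)$, $P(q^a)$ and $R(q^a,q^b)$, with coefficients independent of the target, is universal.
\end{Lemma}

\begin{proof}
By \eqref{eqn_genus_zero} and \eqref{eqn_c2}--\eqref{eqn_F1}, each of these series is universal. Say that $F_1(q^a)$, $P(q^a)$, $G(q^a)$ and $S(q^a)$ have weight $a$, and that $R(q^a,q^b)$ and $M(q^a,q^b)$ have weight $a+b$. The expansion of a series of weight $w$ only involves terms of weight at least $w$. Hence each constant in Definition \ref{def_universal} is a finite sum.
\end{proof}

\subsection{Parity of the meeting numbers}
We use the following case of \cite[Theorem 9.2]{IP18}: if $X$ is a projective Calabi--Yau 4-fold, then $n_{0,\beta}$ has integer pairing with every class in $H^4(X;\bZ)$.

\begin{Lemma}\label{lem_parity}
If $X$ is a projective Calabi--Yau 4-fold, then every $m_{\beta,\gamma}$ is an integer, and every $m_{\beta,\beta}$ is even.
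\end{Lemma}

\begin{proof}
By the cited theorem, $n_{0,\beta}$ is the image of an integral homology class. Therefore the meeting numbers are integers. Since $w_1(X)=w_2(X)=0$, the Wu class $v_4$ equals $w_4(X)$, which is the reduction of $c_2$. Hence $n_{0,\beta}\cdot n_{0,\beta}+c_2\cdot n_{0,\beta}$ is even. By symmetry, the sum in \eqref{eqn_meet_2} is congruent modulo $2$ to $\sum_{2\gamma=\beta}m_{\gamma,\gamma}$. The second statement follows by induction on $\deg\beta$.
\end{proof}

\section{Curves with an automorphism}\label{sec_curves}

This section describes the isotropy strata of the moduli space of stable maps in terms of stacks that do not depend on the target. Throughout, $g\in\{0,1\}$.

\subsection{Labelled curves}

\begin{Definition}
A \emph{labelled curve} is a connected projective nodal curve together with a non-empty set of irreducible components, called \emph{active}, such that every inactive component is stable. The last condition means that $2g'-2+n'>0$, where $g'$ is the genus of its normalization and $n'$ is the number of preimages of nodes on the normalization. In a family, a component is active if and only if its specializations contain an active component.
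\end{Definition}

Let $\frM_g^+$ be the stack of labelled curves of arithmetic genus $g$. This is Costello's stack of weighted curves \cite{Cos06} for the semigroup $\{0,1\}$ with $1+1=1$. It is \'etale over the stack of all nodal curves, and so it is smooth. Write $\frM^+=\frM_0^+\sqcup\frM_1^+$.

A family that satisfies all the conditions except the stability of inactive components has a \emph{stabilization} in $\frM^+$. \'Etale locally, it is obtained by choosing three sections through each active component of a fiber and stabilizing the resulting pointed curves.

For a target $(X,\Lambda)$, let $\Mb_g(X)=\bigsqcup_{\beta\in\Lambda}\Mb_{g,0}(X,\beta)$. Declaring the non-contracted components to be active gives a morphism $\Mb_g(X)\to\frM_g^+$. The virtual class is defined by the relative obstruction theory dual to $R\pi_*f^*T_X$, where $\pi$ is the universal curve and $f$ is the universal map \cite{Beh97}.

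\subsection{The quotient morphism}
Let $\frF_{g,r}$ be the stack of pairs $(C,h)$, where $C\in\frM_g^+$ and $h$ is an automorphism of the labelled curve $C$ that has order $r$ on every fiber. Let $\frF_g=\bigsqcup_{r\ge 1}\frF_{g,r}$. Since we work in characteristic zero, the deformations of $(C,h)$ form the fixed locus of $h$ in the smooth deformation space of $C$. Therefore $\frF_g$ is smooth, and its tangent complex is the $h$-invariant part of that of $\frM_g^+$.

The quotient $C/h$ is a nodal curve of genus at most $g$, and its formation commutes with base change. Call a component of $C/h$ active if it is the image of an active component, and let $\hat C$ be the stabilization. This defines
\[
\rho:\frF_g\to\frM^+,\qquad (C,h)\mapsto\hat C .
\]
Let $\varpi:C\to\hat C$ be the natural map.

\begin{Lemma}\label{lem_inertia}
The inertia stack of $\Mb_g(X)$ is
\[
I\Mb_g(X)=\frF_g\times_{\frM^+}\big(\Mb_0(X)\sqcup\Mb_1(X)\big).
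\]
The $h$-invariant part of the obstruction theory of $\Mb_g(X)$, taken relative to $\frF_g$, is the pull-back of the relative obstruction theory of the second factor.
\end{Lemma}

\begin{proof}
An object of the inertia stack is a stable map $f:C\to X$ with an automorphism $h$. Since $f\circ h=f$, the map $f$ factors through $C/h$. It is constant on inactive components, so $f=\hat f\circ\varpi$ for a unique stable map $\hat f:\hat C\to X$. Conversely, suppose $\hat f$ is a stable map that induces the given labelling of $\hat C$. Then $\hat f\circ\varpi$ is $h$-invariant and contracts exactly the inactive components of $C$, so it is stable. This proves the first statement.

Stabilization only contracts trees of rational curves, so $(R\varpi_*\clO_C)^h=\clO_{\hat C}$. Hence $(R\pi_*f^*T_X)^h=R\hat\pi_*\hat f^*T_X$, which is the second statement.
\end{proof}

\begin{Lemma}\label{lem_proper}
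For every $r$, the restriction of $\rho$ to $\frF_{g,r}$ is proper and of Deligne--Mumford type.
\end{Lemma}

\begin{proof}
The map $\varpi:C\to\hat C$ only contracts inactive components, so it is a stable map. An automorphism of $(C,h)$ over $\hat C$ is an automorphism of this stable map. Hence $\rho$ is of Deligne--Mumford type.

If $\hat C$ has $N$ components, then $C$ has at most $rN$ active components. Since the genus is fixed and the inactive components are stable, the total number of components of $C$ is bounded. Hence $\rho$ is of finite type on $\frF_{g,r}$.

We check the valuative criterion. Let $\hat\clC$ be a labelled curve over a discrete valuation ring, and suppose its generic fiber is lifted to $\frF_{g,r}$. After a finite base change, $\varpi$ extends uniquely to a stable map $\varpi:\clC\to\hat\clC$. By uniqueness, $h$ extends as well, and it still has order $r$ on the special fiber. Call a component of a fiber of $\clC$ active if it maps onto an active component. Every extension of the given lift must be of this form, which proves the uniqueness part of the criterion.

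The induced map $\clC/h\to\hat\clC$ has degree one over every component of the special fiber, because it does so on the generic fiber. After a further base change, choose three disjoint sections of $\hat\clC$ through general points of each active component of the special fiber. They lift uniquely to $\clC/h$. The stabilization of the pointed curve $\clC/h$ and the pointed curve $\hat\clC$ are both stable, and they have the same generic fiber. Hence they are isomorphic, and $\clC/h\to\hat\clC$ is the stabilization map.

Finally, an inactive component of the special fiber of $\clC$ is either contracted by the stable map $\varpi$, or it covers an inactive component of $\hat\clC$ and has nodes over all the nodes of that component. In both cases it is stable. So $(\clC,h)$ is the required extension.
\end{proof}

\subsection{Types of strata}
Let $\frF$ be a connected component of $\frF_g$. Since $\frF_g$ is smooth, $\frF$ is irreducible.

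\begin{Definition}
The \emph{type} of $\frF$ is the pair $(\Gamma,w)$ defined as follows. The graph $\Gamma$ is the dual graph of $\hat C$ at the generic point of $\frF$, with the genus and the label of each vertex. For each active vertex $v$, the integer $w_v\ge1$ is the degree of $\varpi$ over the corresponding component. We write $g(\Gamma)$ for the arithmetic genus of $\hat C$, and $k(\Gamma)$ for the number of edges.
\end{Definition}

\begin{Lemma}\label{lem_finite}
Only finitely many components of $\frF_g$ have a given type.
\end{Lemma}

\begin{proof}
At the generic point, $C$ has at most $\sum w_v$ active components, so it has a bounded number of components and nodes. Hence a bounded power of $h$ preserves every component and every branch of every node. On an active component over $v$, this power has order at most $w_v$. The normalization of an inactive component is a stable pointed curve of genus at most one, so the order there is at most $6$. Therefore the order of $h$ is bounded in terms of the type. The curves with dual graph $\Gamma$ form a substack of $\frM^+$ of finite type, and the result follows from Lemma \ref{lem_proper}.
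\end{proof}

Let $\frM_\Gamma$ be the stack of labelled curves together with $k(\Gamma)$ nodes and an identification of the resulting decomposition with $\Gamma$. Here a vertex is active exactly when its piece contains an active component. The stack $\frM_\Gamma$ is smooth and irreducible, and it is finite over $\frM^+$.

The singular locus of the family $\hat C$ is finite and unramified over $\frF$. Since $\frF$ is normal, the closure of the generic nodes is finite and \'etale over $\frF$. Therefore there is a finite \'etale cover $\frF'\to\frF$ on which $\rho$ lifts to a morphism
\[
\rho':\frF'\to\frM_\Gamma ,
\]
such that $\varpi$ has degree $w_v$ over the piece indexed by $v$. By Lemma \ref{lem_proper}, $\rho'$ is proper and of Deligne--Mumford type.

For a target $(X,\Lambda)$ of dimension $D$, we have
\[
\frM_\Gamma\times_{\frM^+}\Mb_{g(\Gamma)}(X)=\bigsqcup_{\vec\beta}\Mb_\Gamma(X,\vec\beta),
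\]
where $\vec\beta$ assigns a class $\beta_v\in\Lambda$ to every active vertex. By \cite{Beh97}, the induced virtual class of $\Mb_\Gamma(X,\vec\beta)$ is the product of the virtual classes of the vertices, cut down by one diagonal of $X$ for each edge. Its dimension is
\begin{equation}\label{eqn_vdim}
(D-3)\big(1-g(\Gamma)\big)-k(\Gamma).
\end{equation}
If $\hat f\in\Mb_\Gamma(X,\vec\beta)$, then the class of $\hat f\circ\varpi$ is $\sum w_v\beta_v$.

\subsection{Bundles on labelled curves}
Fix $D$. Let $\frB_\Gamma$ be the stack of pairs $(\hat C,V)$, where $\hat C\in\frM_\Gamma$ and $V$ is a vector bundle of rank $D$ on $\hat C$ with trivialized determinant. Deformations of bundles on curves are unobstructed, so $\frB_\Gamma$ is smooth over $\frM_\Gamma$. For a target of dimension $D$, the bundle $V=\hat f^*T_X$ defines
\[
u:\Mb_\Gamma(X,\vec\beta)\to\frB_\Gamma .
\]

Let $\Gamma_1$ be the graph with one active vertex of genus one and no edge. Let $\Gamma_0$ be the graph with one active vertex of genus zero and no edge. Let $\Gamma_{00}$ be the graph with two active vertices of genus zero joined by an edge. All cohomology groups will have complex coefficients.

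\begin{Lemma}\label{lem_bundles}
\begin{enumerate}
\item The stacks $\frB_{\Gamma_1}$, $\frB_{\Gamma_0}$ and $\frB_{\Gamma_{00}}$ are connected.
\item If $D=4$, then $H^2(\frB_{\Gamma_0})$ has a basis given by $\kappa:=\hat\pi_*c_2(V)$ and the class $\delta$ of the divisor of nodal curves.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The stack of $\SL_D$-bundles on a smooth projective curve is connected. A bundle on two rational curves meeting at a point consists of two bundles and a gluing map in $\SL_D$, so the stack of these is also connected. Thus the generic fiber of $\frB_\Gamma\to\frM_\Gamma$ is connected. Since this morphism is open and $\frM_\Gamma$ is irreducible, the statement follows.

(2) The open substack on which $\hat C$ is smooth and $V$ is trivial is the classifying stack of $\PGL_2\times\SL_4$, which has $H^2=0$. Its complement contains exactly two irreducible divisors. One is the nodal locus. Its generic curve has two components, both active by stability, and it is irreducible by Part (1). The other is the closure of the locus where $\hat C$ is smooth and $V\cong\clO(1)\oplus\clO(-1)\oplus\clO^2$. Indeed, the locus $V\cong\bigoplus\clO(a_i)$ has codimension $\sum_{i,j}\max(a_i-a_j-1,0)$, which exceeds $1$ for every other non-trivial splitting type with $\sum a_i=0$. Since $\frB_{\Gamma_0}$ is smooth, the long exact sequence of the pair gives $\dim H^2(\frB_{\Gamma_0})\le2$.

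Consider two families over $\bP^1$, with all components active. The first is $\bP^1\times\bP^1$ with $V=\clO(1,1)\oplus\clO(-1,-1)\oplus\clO^2$; it has $\kappa\neq0$ and $\delta=0$. The second is the blow-up of $\bP^1\times\bP^1$ at a point with the trivial bundle; it has $\kappa=0$ and $\delta\ne0$. Hence $\kappa$ and $\delta$ are linearly independent.
\end{proof}

\section{Universal correction terms}\label{sec_universal}

\subsection{Preliminaries}
Let $\clO^{\vir}$ be the virtual structure sheaf \cite{Lee04}, and define
\[
\chi_g(q):=\sum_\beta\chi\big(\Mb_{g,0}(X,\beta),\clO^{\vir}\big)\,q^\beta .
\]
Since the moduli spaces are proper, this series has integer coefficients.

We use two general results. The first is the virtual Kawasaki formula \cite{Ton14}; see also \cite{RS21}. Suppose $T=\sum_\zeta T_\zeta$ is a class of perfect complexes with an automorphism $h$ of finite order, decomposed according to the eigenvalues $\zeta$ of $h$. Define
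\[
\Phi(T):=\td(T_1)\prod_{\zeta\neq1}\ \prod_{x}\frac1{1-\zeta^{-1}e^{-x}},
\]
where $x$ runs over the Chern roots of $T_\zeta$. This expression is invertible and multiplicative, so it is defined for virtual bundles, and it is a power series in the Chern characters of the $T_\zeta$.

\begin{Theorem}[Virtual Kawasaki formula]\label{thm_Kawasaki}
Let $\Mb=\Mb_{g,0}(X,\beta)$, let $T^{\vir}$ be its virtual tangent bundle, and let $L$ be a line bundle on $\Mb$. Then
\[
\chi(\Mb,L\otimes\clO^{\vir})=\int_{[I\Mb]^{\vir}}\zeta_L\,e^{c_1(L)}\,\Phi(T^{\vir}).
\]
Here $[I\Mb]^{\vir}$ is defined by the invariant part of the obstruction theory, and the locally constant function $\zeta_L$ is the eigenvalue of $h$ on $L$.
\end{Theorem}

The second result is the compatibility of virtual classes with proper push-forward and base change. We use it in the form given for Artin stacks by Khan \cite{Kha19}.

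\begin{Theorem}\label{thm_Gysin}
Suppose $Q:\frY\to\frB$ is a proper morphism of Deligne--Mumford type between smooth Artin stacks. Then there is an $H^*(\frB)$-linear Gysin map $Q_!:H^*(\frY)\to H^*(\frB)$ with the following property. For every proper quasi-smooth derived Deligne--Mumford stack $Z$, every morphism $u:Z\to\frB$, and every $\phi\in H^*(\frY)$,
\[
\int_{[Z\times_\frB\frY]^{\vir}}\phi=\int_{[Z]^{\vir}}u^*Q_!\phi,
\]
where the fiber product is derived.
\end{Theorem}

\subsection{The contribution of a stratum}
By Lemma \ref{lem_inertia} and Theorem \ref{thm_Kawasaki}, the series $\chi_g$ is a sum over the components $\frF$ of $\frF_g$. Let $\chi_\frF(q)$ be the term given by $\frF$.

\begin{Proposition}\label{prop_stratum}
Fix $D$, and suppose $\frF$ has type $(\Gamma,w)$. Then there is a class $\Theta_\frF\in\prod_iH^{2i}(\frB_\Gamma)$ such that for every target of dimension $D$,
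\[
\chi_\frF(q)=\sum_{\vec\beta}q^{\sum w_v\beta_v}\int_{[\Mb_\Gamma(X,\vec\beta)]^{\vir}}u^*\Theta_\frF .
\]
\end{Proposition}

\begin{proof}
Let $\frF'\to\frF$ be the cover from Section \ref{sec_curves}, and let $e$ be its degree. Define $\frY=\frF'\times_{\frM_\Gamma}\frB_\Gamma$. This stack is smooth, and the projection $Q:\frY\to\frB_\Gamma$ is proper and of Deligne--Mumford type.

Over $\frY$ we have the curve $\pi:C\to\frY$, the automorphism $h$, the map $\varpi:C\to\hat C$, and the bundle $V$ on $\hat C$. Hence
\[
\mathbb T:=R\pi_*\varpi^*V+T_{\frM_g^+}
\]
is a class of perfect complexes on $\frY$ with an action of $h$. Define
\[
\Theta_\frF:=\frac1e\,Q_!\,\Phi(\mathbb T).
\]
This class does not depend on a target.

By Lemma \ref{lem_inertia}, the pull-back of $I\Mb_g(X)$ to $\frF'$ is the disjoint union over $\vec\beta$ of
\[
\Mb_\Gamma(X,\vec\beta)\times_{\frM_\Gamma}\frF'=\Mb_\Gamma(X,\vec\beta)\times_{\frB_\Gamma}\frY .
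\]
The same lemma shows that its virtual class is that of the derived fiber product on the left. This equals the derived fiber product on the right, because $\frB_\Gamma$ is smooth over $\frM_\Gamma$. On this stack we have $f^*T_X=\varpi^*V$, so $T^{\vir}$ is the pull-back of $\mathbb T$. The map $f$ has class $\sum w_v\beta_v$. The result now follows from Theorem \ref{thm_Gysin}.
\end{proof}

\subsection{Targets of dimension four}

\begin{Proposition}\label{prop_universal}
The series $\chi_0$ and $\chi_1$ are universal.
\end{Proposition}

\begin{proof}
Let $\frF$ have type $(\Gamma,w)$. By Proposition \ref{prop_stratum}, $\chi_\frF=0$ whenever \eqref{eqn_vdim} is negative. Since $D=4$, it remains to consider $g(\Gamma)+k(\Gamma)\le1$. An inactive vertex of genus zero has at least three edges, so $\Gamma$ is one of $\Gamma_1$, $\Gamma_{00}$, $\Gamma_0$.

If $\Gamma=\Gamma_1$ or $\Gamma_{00}$, the virtual dimension is zero. Only the degree zero part of $\Theta_\frF$ contributes, and by Lemma \ref{lem_bundles}(1) this part is a constant $c$. The virtual class has degree $N_{1,\beta}$ in the first case, and $N_{0,\beta}\cdot N_{0,\gamma}$ in the second. Hence
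\[
\chi_\frF=c\,F_1(q^{w})\qquad\text{or}\qquad\chi_\frF=c\,R(q^{w_1},q^{w_2})
\]
respectively.

If $\Gamma=\Gamma_0$, the virtual dimension is one. By Lemma \ref{lem_bundles}(2), the degree two part of $\Theta_\frF$ is $c\kappa+c'\delta$ for constants $c,c'$. The universal curve over $\Mb_{0,0}(X,\beta)$ is $\Mb_{0,1}(X,\beta)$, so
\[
\int_{[\Mb_{0,0}(X,\beta)]^{\vir}}u^*\kappa=c_2\cdot N_{0,\beta}.
\]
The nodal divisor is the image of $\frM_{\Gamma_{00}}$ under a map of degree two, so
\[
\int_{[\Mb_{0,0}(X,\beta)]^{\vir}}u^*\delta=\frac12\sum_{\gamma+\gamma'=\beta}N_{0,\gamma}\cdot N_{0,\gamma'}.
\]
Hence $\chi_\frF=c\,P(q^w)+\frac{c'}2R(q^w,q^w)$.

By Lemma \ref{lem_finite}, the sum over $\frF$ is a linear combination of the series $F_1(q^a)$, $P(q^a)$ and $R(q^a,q^b)$, with coefficients independent of the target. Lemma \ref{lem_universal} completes the proof.
\end{proof}

\subsection{Targets of arbitrary dimension}
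In higher dimensions, we separate the strata with $g(\Gamma)=1$ from the others by twisting with the Hodge bundle. The denominator $(1-z^4)(1-z^6)$ below is familiar from the $K$-theory of $\Mb_{1,n}$; see \cite{LQ14}.

\begin{Proposition}\label{prop_24}
Fix $D$. For a target of dimension $D$, let $U(q)$ be the sum of $\chi_\frF(q)$ over the components of $\frF_1$ with $g(\Gamma)=1$. Then:
\begin{enumerate}
\item there are constants $A'_a$, depending only on $D$, such that $U=\sum_aA'_aF_1(q^a)$;
\item $24\,U$ has integer coefficients.
\end{enumerate}
\end{Proposition}

\begin{proof}
When $g(\Gamma)=1$, the dimension \eqref{eqn_vdim} equals $-k(\Gamma)$. So only $\Gamma_1$ contributes, and Part (1) follows as in the proof of Proposition \ref{prop_universal}.

Fix $\beta$, and let $U_\beta$ be the coefficient of $q^\beta$ in $U$. Let $L=\pi_*\omega_\pi$ be the Hodge line bundle on $\Mb=\Mb_{1,0}(X,\beta)$, and let
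\[
a_j:=\chi(\Mb,L^{j}\otimes\clO^{\vir})\in\bZ .
\]
We apply Theorem \ref{thm_Kawasaki} to $L^j$. The invariant part of $H^0(C,\omega_C)$ is $H^0(\hat C,\omega_{\hat C})$.

If $g(\Gamma)=1$, then $h$ acts trivially on $L$, and $L$ is pulled back from $\frM_\Gamma$. By the linearity of $Q_!$, twisting by $L^j$ multiplies $\Theta_\frF$ by $e^{jc_1(L)}$. This does not change the degree zero part, so these strata contribute $U_\beta$ to every $a_j$.

If $g(\Gamma)=0$, then $h$ acts on $L$ by a root of unity $\zeta\neq1$, and the contribution is $\zeta^j$ times a polynomial in $j$. Only finitely many components of $I\Mb$ occur. Therefore
\begin{equation}\label{eqn_pole}
\sum_{j\ge0}a_jz^j=\frac{U_\beta}{1-z}+(\text{a rational function that is regular at }z=1).
\end{equation}

The Eisenstein series $E_4$ and $E_6$ are sections of the fourth and sixth powers of the Hodge bundle on $\Mb_{1,1}$, and they have no common zero. Pull them back to $\Mb_{1,1}(X,\beta)$. Since $\pi_*\clO=\clO$, they descend to sections of $L^4$ and $L^6$ on $\Mb$. Their Koszul complex is exact, so $a_j-a_{j+4}-a_{j+6}+a_{j+10}=0$. Hence
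\[
\sum_{j\ge0}a_jz^j=\frac{\varphi(z)}{(1-z^4)(1-z^6)}\qquad\text{for some }\varphi\in\bZ[z].
\]
By \eqref{eqn_pole}, the pole at $z=1$ is at most simple. So $\varphi=(1-z)\psi$ with $\psi\in\bZ[z]$, and $U_\beta=\psi(1)/24$.
\end{proof}

\section{Local models}\label{sec_models}

\subsection{An isolated elliptic curve}
Let $D\ge3$. Choose an elliptic curve $E$ and non-torsion line bundles $L_1,\dots,L_{D-1}$ of degree zero on $E$ whose tensor product is trivial. Let $X_E$ be the total space of $\bigoplus L_i$. Let $\epsilon$ be the class of the zero section, and let $\Lambda$ consist of its positive multiples.

\begin{Lemma}\label{lem_elliptic}
The pair $(X_E,\Lambda)$ is a target, and
\[
F_1=\sum_{d\ge1}\frac{\sigma(d)}dq^{d\epsilon},\qquad\chi_0=0,\qquad\chi_1=U=\sum_{d\ge1}\sigma(d)\,q^{d\epsilon}.
\]
If $D=4$, then $G=q^\epsilon$ and $S=M=0$.
\end{Lemma}

\begin{proof}
The pull-back of $L_i$ to a smooth curve under a finite map is non-trivial and has degree zero, so it has no non-zero section. Therefore every complete curve in $X_E$ is the zero section, and $(X_E,\Lambda)$ is a target. There are no non-constant maps of genus zero.

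A stable map of genus one and class $d\epsilon$ is an \'etale cover of $E$. There are $\sigma(d)$ such covers, and each has a group of $d$ automorphisms, all of which are translations. The normal bundle of such a map has no cohomology, so the moduli space is smooth of dimension zero. The formulas for $F_1$ and $\chi_1$ follow. All quotient curves have genus one, so $U=\chi_1$. The last statement follows from \eqref{eqn_c2}--\eqref{eqn_F1}.
\end{proof}

\subsection{Families of $A_1$ and $A_2$ surfaces}
For $\ell=1,2$, let $\Sigma$ be the minimal resolution of the surface $xy=z^{\ell+1}$. The classes $\alpha_1,\dots,\alpha_\ell$ of its exceptional curves are the simple roots of $A_\ell$, and the intersection form is the negative of the Cartan matrix. The action
\[
t\cdot(x,y,z)=(t^{\ell+1}x,\,y,\,tz)
\]
of $\bC^*$ lifts to $\Sigma$, and it scales the symplectic form $dx\wedge dz/x$ with weight one.

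We recall the following facts from \cite[Section 2]{Mau09}. For $\beta\neq0$, the proper stack $\Mb_{g,n}(\Sigma,\beta)$ carries an equivariant \emph{reduced} virtual class of dimension $g+n$. The ordinary equivariant virtual class is the reduced class multiplied by the weight of $\wedge^2T_\Sigma$. Let $\lambda$ be the first Chern class of the Hodge bundle in genus one. If $\beta=d\alpha$ for a positive root $\alpha$, then
\begin{equation}\label{eqn_reduced}
\int_{[\Mb_{0,0}(\Sigma,\beta)]^{\red}}1=\frac1{d^3},\qquad\int_{[\Mb_{1,0}(\Sigma,\beta)]^{\red}}(-\lambda)=\frac1{12d}.
\end{equation}
For all other $\beta$, both integrals vanish. Indeed, they are the Gromov--Witten invariants of a 3-fold whose complete curves are disjoint $(-1,-1)$-curves, one for each positive root \cite{BKL01}, and the contributions of such a curve are computed in \cite{FP00}.

Let $Y$ be the blow-up of $\bP^2$ at eight points, and write $K$ for its canonical class, so that $K^2=1$. Let $X_\ell\to Y$ be the bundle with fiber $\Sigma$ associated to the canonical bundle of $Y$, so that the coordinate $z$ takes values in that line bundle. Let $T'$ be the vertical tangent bundle. The symplectic form identifies $\wedge^2T'$ with the pull-back of the canonical bundle of $Y$. Hence $X_\ell$ is a quasi-projective Calabi--Yau 4-fold.

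Let $\Lambda$ be the set of non-zero combinations of the $\alpha_i$ with non-negative integer coefficients. A stable map with class in $\Lambda$ has its image in the exceptional set of a fiber. Therefore $(X_\ell,\Lambda)$ is a target.

\begin{Lemma}\label{lem_ADE}
The invariants of $X_1$ and $X_2$ are as follows.
\begin{enumerate}
\item For $X_1$, we have $G=0$, $S=q^{\alpha_1}$ and $M=0$. The coefficient of $q^{\alpha_1}$ in $\chi_0$ is $-1$.
\item For $X_2$, we have $G=0$, $S=q^{\alpha_1}+q^{\alpha_2}+q^{\alpha_1+\alpha_2}$ and $M=q^{\alpha_1}p^{\alpha_2}+q^{\alpha_2}p^{\alpha_1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The stack $\Mb_{g,n}(X_\ell,\beta)$ is the bundle over $Y$ with fiber $\Mb_{g,n}(\Sigma,\beta)$. The equivariant reduced class defines a fiberwise class $[\Mb/Y]^{\red}$ on it. The sequence $0\to T'\to T_{X_\ell}\to T_Y\to0$ gives
\begin{equation}\label{eqn_family}
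[\Mb_{g,n}(X_\ell,\beta)]^{\vir}=e(\mathbb E^\vee\otimes T_Y)\cdot K\cap[\Mb/Y]^{\red},
\end{equation}
where $\mathbb E$ is the Hodge bundle, of rank $g$.

\medskip
\textbf{Step 1: genus one.} We have $e(\mathbb E^\vee\otimes T_Y)=c_2(Y)+\lambda K+\lambda^2$. Since $K\cdot c_2(Y)=0$ and $\lambda^2=0$, Equations \eqref{eqn_reduced} and \eqref{eqn_family} give $N_{1,d\alpha}=-K^2/(12d)$ for positive roots $\alpha$, and $N_{1,\beta}=0$ for all other classes. Hence
\begin{equation}\label{eqn_F1_ADE}
F_1=-\frac1{12}\sum_{\alpha>0}\sum_{d\ge1}\frac{q^{d\alpha}}d .
\end{equation}

\medskip
\textbf{Step 2: genus zero.} Let $Z_i\subset X_\ell$ be the $\bP^1$-bundle over $Y$ swept out by the $i$-th exceptional curve. For $\alpha=\sum a_i\alpha_i$, let $Z_\alpha=\sum a_i[Z_i]$. The class $\ev_*[\Mb_{0,1}/Y]^{\red}$ has complex dimension three and is supported on $\bigcup Z_i$. It is therefore a combination of the $[Z_i]$, and its coefficients can be computed on one fiber. By the divisor equation and \eqref{eqn_reduced}, it equals $Z_\alpha/d^2$ if $\beta=d\alpha$ for a positive root $\alpha$, and it is zero otherwise. By \eqref{eqn_family} and \eqref{eqn_genus_zero},
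\[
n_{0,\alpha}=K\cap Z_\alpha\quad\text{for positive roots }\alpha,\qquad n_{0,\beta}=0\quad\text{otherwise.}
\]
Since $K^2=1$, the number $n_{0,\alpha}\cdot n_{0,\alpha'}$ equals the intersection number $\alpha\cdot\alpha'$ in $\Sigma$.

Let $\tau$ be the first Chern class of the vertical tangent bundle of $Z_i\to Y$. On $Z_i$ we have $c_2(T')=\tau(K-\tau)$, and $\tau^2$ is pulled back from $Y$. The class $c_2(X_\ell)-c_2(T')$ is also pulled back from $Y$. The product of $K$ with a degree four class from $Y$ vanishes, so
\[
c_2\cdot n_{0,\alpha_i}=\int_{Z_i}K^2\,\tau=2 .
\]
For $X_2$, it follows that $c_2\cdot n_{0,\alpha_1+\alpha_2}=4$.

\medskip
\textbf{Step 3: the series $G$, $S$ and $M$.} Every root satisfies $\alpha\cdot\alpha=-2$. For $A_2$, we also have $\alpha_1\cdot\alpha_2=1$ and $\alpha_i\cdot(\alpha_1+\alpha_2)=-1$. By Step 2, the stated series $S$ and $M$ satisfy \eqref{eqn_c2} and \eqref{eqn_pairing}. In both cases $S=\sum_{\alpha>0}q^\alpha$, so \eqref{eqn_F1} and \eqref{eqn_F1_ADE} give $G=0$.

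\medskip
\textbf{Step 4: the coefficient in $\chi_0$.} We have $\Mb_{0,0}(X_1,\alpha_1)\cong Y$. The normal bundle of $Z_1$ in $X_1$ has first Chern class $K-\tau$, so the obstruction bundle is the canonical bundle of $Y$. By Riemann--Roch, the virtual Euler characteristic is
\[
\chi(Y,\clO)-\chi(Y,\clO(-K))=-K^2=-1.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec_proofs}

We will use the following observation. Suppose $V(q)$ is a series over $\Lambda$, and $c_1,c_2,\dots$ are integers with $c_1=\pm1$. If $\sum_ac_aV(q^a)$ has integer coefficients, then so does $V$. This follows by induction on the degree.

\begin{proof}[Proof of Theorem \ref{thm_KP}]
By Proposition \ref{prop_universal}, there are constants such that for $g=0,1$ and for every 4-dimensional target,
\begin{equation}\label{eqn_master}
\chi_g=\sum_aA^g_a\,G(q^a)+\sum_aB^g_a\,S(q^a)+\sum_{a,b}C^g_{a,b}\,M(q^a,q^b),\qquad C^g_{a,b}=C^g_{b,a}.
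\end{equation}
The left-hand side always has integer coefficients.

\medskip
\textbf{Step 1.} We apply \eqref{eqn_master} to the local models. For $X_E$, Lemma \ref{lem_elliptic} gives $A^0_a=0$ and $A^1_a=\sigma(a)$. For $X_1$, Lemma \ref{lem_ADE} gives $B^g_a\in\bZ$ and $B^0_1=-1$. For $X_2$ and $a,b\ge1$, the coefficient of $q^{a\alpha_1+b\alpha_2}$ on the right-hand side is $2C^g_{a,b}$ if $a\ne b$, and $2C^g_{a,a}+B^g_a$ if $a=b$. Hence $2C^g_{a,b}\in\bZ$ for all $a,b$.

\medskip
\textbf{Step 2.} Now let $X$ be projective. The coefficient of $q^\beta$ in the last sum of \eqref{eqn_master} is
\[
\sum_{a\gamma+b\gamma'=\beta}C^g_{a,b}\,m_{\gamma,\gamma'} .
\]
Consider the involution that exchanges $(a,\gamma)$ with $(b,\gamma')$. A free orbit contributes $2C^g_{a,b}\,m_{\gamma,\gamma'}$, and a fixed point contributes $C^g_{a,a}\,m_{\gamma,\gamma}$. Both are integers by Step 1 and Lemma \ref{lem_parity}. So the last sum of \eqref{eqn_master} has integer coefficients.

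\medskip
\textbf{Step 3.} Take $g=0$. Since $A^0_a=0$, the series $\sum_aB^0_aS(q^a)$ has integer coefficients. Since $B^0_a\in\bZ$ and $B^0_1=-1$, so does $S$.

\medskip
\textbf{Step 4.} Take $g=1$. By Steps 1--3, the series $\sum_a\sigma(a)G(q^a)$ has integer coefficients. Hence so does $G$, that is, $n_{1,\beta}\in\bZ$ for all $\beta$.

\medskip
By Lemma \ref{lem_parity}, the coefficients of $M(q,q)$ are even. So $c_2\cdot n_{0,\beta}$ is even by \eqref{eqn_c2}. Finally, we have
\begin{equation}\label{eqn_eta}
\sum_{d\ge1}\frac{\sigma(d)}dz^d=-\sum_{j\ge1}\log(1-z^j),
\end{equation}
and so \eqref{eqn_F1} gives
\[
\exp(12F_1)=\prod_\beta(1-q^\beta)^{s_\beta}\prod_\beta\prod_{j\ge1}(1-q^{j\beta})^{-12\,n_{1,\beta}} .
\]
All the exponents are integers, so this series has integer coefficients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_24}]
For a target of dimension $D$, define $H(q)=\sum\nu_\beta q^\beta$ by
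\[
F_1=\sum_{d\ge1}\frac{\sigma(d)}dH(q^d).
\]
By Proposition \ref{prop_24}(1), we have $U=\sum_aA_aH(q^a)$ for constants $A_a$ that depend only on $D$. For the target $X_E$, Lemma \ref{lem_elliptic} gives $H=q^\epsilon$, and hence $A_a=\sigma(a)$. By Proposition \ref{prop_24}(2), the series $\sum_a\sigma(a)\cdot24H(q^a)$ has integer coefficients for every target. Therefore $24\nu_\beta\in\bZ$ for all $\beta$. By \eqref{eqn_eta},
\[
\exp(24F_1)=\prod_\beta\prod_{j\ge1}(1-q^{j\beta})^{-24\nu_\beta},
\]
and the theorem follows.
\end{proof}

\end{document}
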